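\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}

\begin{document}

\begin{abstract}
Bombieri and Giusti proposed the estimate $\sup_{B_R}|\nabla u|\le C(1+R^{-1}\sup_{B_R}|u|)$ for entire solutions of the minimal surface equation, as a way to prove that they grow polynomially. We show that in all sufficiently high dimensions this estimate fails for every dimensional constant $C$. In fact the size of an entire solution on one ball gives no bound at all on a larger ball. To prove this we construct a complete area-minimizing graph over a proper subdomain of $\R^n$ and obtain it as a limit of entire minimal graphs. As an application, the exponent $n-2$ in the gradient estimate that comes from the Green function is optimal up to an additive absolute constant. Whether each individual entire solution has polynomial growth remains open.
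\end{abstract}

\title[Complete minimal graphs that are not entire]{Complete minimal graphs that are not entire and the Bombieri--Giusti gradient estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
For $n\ge8$ the minimal surface equation
\begin{equation}\label{mse}
\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0
\end{equation}
has nonaffine solutions on all of $\R^n$ (cf. \cite{BDG,Sim89}). How fast such solutions can grow is one of the oldest questions about them (cf. \cite{BG,Guo,Mooney,Sim89}). At the end of their paper on the Harnack inequality, Bombieri and Giusti \cite{BG} proposed the estimate
\begin{equation}\label{BGest}
\sup_{B_R}|\nabla u|\le C\Big(1+\frac1R\sup_{B_R}|u|\Big)\qquad\text{for all }R>0.
\end{equation}
Integrating \eqref{BGest} in $R$ gives polynomial growth. More recently, Guo \cite{Guo} derived a gradient estimate from lower bounds for the Green function of the graph, and pointed out that it stops short of \eqref{BGest}.

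We show that \eqref{BGest} is false as an \textit{a priori} estimate. The cause is a loss of compactness: a sequence of entire minimal graphs can converge to a graph that is no longer entire.

\subsection{Complete minimal graphs over proper domains}
Limits of entire minimal graphs are generalized solutions in the sense of Miranda \cite{Mir}, \cite[Chapter 16]{Giusti}, which may take the values $\pm\infty$. Vertical cylinders are the obvious examples. The theory also leaves room for a complete graph over a proper subdomain, a global counterpart of the graphs of Jenkins and Serrin \cite{JS}. To our knowledge no area-minimizing example of this kind was known.

We call an open set of locally least perimeter a \textbf{minimizer}. Our main result is the following.

\begin{theorem}\label{main}
There are absolute constants $n_0$ and $m_0$ with the following property. For every $n\ge n_0$ there exist a domain $\Omega\subsetneq\R^n$, a solution $u$ of \eqref{mse} in $\Omega$, and entire solutions $u_j$ of \eqref{mse} such that:
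\begin{enumerate}
\item[(i)] $\Omega=E_+\setminus\overline{E_-}$, where $E_\pm$ are minimizers in $\R^n$ with nonempty boundaries and $\overline{E_-}\subset E_+$. The function $u$ tends to $\pm\infty$ at every point of $\partial E_\pm$. Its graph is a smooth, complete, area-minimizing boundary in $\R^{n+1}$.
\item[(ii)] $u_j\to u$ in $C^\infty_{\mathrm{loc}}(\Omega)$, and $|u_j(x)|\to\infty$ for every $x\notin\Omega$.
\item[(iii)] The graphs of $u$ and of all $u_j$ have the same tangent cone $\C\times\R$ at infinity. The cone $\C$ is strictly stable, strictly minimizing, and smooth away from $0$. Moreover $|u_j(x)|\le C_j(1+|x|)^{m_0}$.
\end{enumerate}
\end{theorem}

\subsection{Failure of the Bombieri--Giusti estimate}
Parts (i) and (ii) rule out every \textit{a priori} growth bound, polynomial or not.

\begin{corollary}\label{nobound}
Let $n\ge n_0$ and $R>1$. There are entire solutions $v_j$ of \eqref{mse} on $\R^n$ with
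\[
\sup_j\|v_j\|_{C^k(B_1)}<\infty\ \text{ for every }k,\qquad \sup_{B_R}|v_j|\to\infty .
\]
In particular, there is no constant $C=C(n)$ such that \eqref{BGest} holds for all entire solutions on $\R^n$.
\end{corollary}

Simon \cite{Sim89} proved polynomial growth under hypotheses on the tangent cylinder at infinity. By Theorem~\ref{main}(iii), the constant in \eqref{BGest} is not uniform even among solutions of bounded growth order that share one strictly stable, strictly minimizing tangent cylinder.

\begin{remark}
We do not settle whether every individual entire solution has polynomial growth, nor whether \eqref{BGest} holds with $C$ depending on $u$. Each $u_j$ above grows polynomially. We also do not compute $n_0$.
\end{remark}

\subsection{The exponent in the Green function estimate}
Let $\Sigma$ be an entire minimal graph through $0\in\R^{n+1}$, and regard $W=\sqrt{1+|\nabla u|^2}$ as a function on $\Sigma$. The proof of \cite[Corollary 7.7]{Guo} compares $1/W$ with the Green function of $\Sigma$. It gives
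\begin{equation}\label{green}
W(X)\le C(n)\,|X|^{\kappa}\sup_{\Sigma\cap \overline{B_1}}W\qquad\text{for }X\in\Sigma,\ |X|\ge1,
\end{equation}
with $\kappa=n-2$. Our examples show that this exponent is nearly the best possible.

\begin{theorem}\label{exponent}
Let $n\ge n_0$. If \eqref{green} holds for all entire minimal graphs through the origin of $\R^{n+1}$, then $\kappa\ge n-1-m_0$.
\end{theorem}

\subsection{The idea of the construction}
Consider minimal hypersurfaces in $\R^{N+1}\times\R^3$ that are invariant under $O(N+1)$, and let $s$ be the radial variable in $\R^{N+1}$. For large $N$ they resemble mean curvature flows in $\R^3$ with time $-s^2/2N$, much as in Ilmanen's elliptic regularization \cite{Ilm}. Our cone $\C$ corresponds to a shrinking torus of the type found by Angenent \cite{Ang}.

We perturb $\C$ at infinity so that the torus becomes extinct early. We then prescribe the level sets of an entire solution to be inward and outward displacements of the perturbed cone. Somewhere in this family the hole of the torus has to close, and it has to close where $s>0$. An invariant minimizer cannot be singular there, because the orbits are too large. So, as the graphs become steeper, their level sets jump across an open region. This region is $\Omega$.

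Mean curvature flow is only a guide here and is not used in the proofs. The shooting argument is modeled on \cite{Ang,DK}. Minimal hypersurfaces of spheres generated by closed curves in this way are known, see for instance \cite{CS}; what we need are bounds uniform in $N$. The proof that $\C$ minimizes is a case of Lawlor's method \cite{Law}. Building entire graphs from barriers goes back to \cite{BDG}, and the Jacobi field on $\C\times\R$ that we use is the one in \cite{Sim89}.

The paper is organized as follows. Section~\ref{prelim} collects facts about minimizers and cones. In Section~\ref{cone} we construct $\C$. In Section~\ref{touch} we show that minimizers with the perturbed asymptotics cannot touch the axis of the torus from one side. In Section~\ref{entire} we construct the entire graphs. In Section~\ref{limit} we pass to the limit and prove the results above.

\section{Preliminaries}\label{prelim}

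\subsection{Minimizers}
We represent a set of locally least perimeter in $\R^d$ by the open set $E$ of points that have a neighborhood contained in it up to a null set. The \textbf{exterior} of $E$ is $\R^d\setminus\overline E$. We use the following known facts.

\begin{enumerate}
\item[(F1)] (\cite{Giusti,Sim83}) The singular set of $\partial E$ has dimension at most $d-8$. Every sequence of minimizers has a subsequence converging in $L^1_{\mathrm{loc}}$ to a minimizer $E$. The boundaries then converge locally in Hausdorff distance, and smoothly near regular points. A compact subset of $E$, or of its exterior, eventually lies in the approximating sets, or in their exteriors. The set $F\times\R$ is a minimizer if and only if $F$ is.
\item[(F2)] (\cite[Theorem 1]{BG}; see also \cite[Lemmas 3.1 and 7.3]{Guo}) The regular part of $\partial E$ is connected. By analyticity, two minimizers in $\R^d$ whose boundaries share a set of positive $\HH^{d-1}$ measure have the same boundary.
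\item[(F3)] (\cite{Sim87} together with (F2)) If $E,F$ are minimizers in $\R^d$ and $E\subset F$ near a point of $\partial E\cap\partial F$, then $E=F$.
\end{enumerate}
A nonempty minimizing boundary is unbounded. Hence, by (F2), two minimizers that agree outside a compact set are equal.

\begin{lemma}\label{unbounded}
If $E,F$ are minimizers in $\R^d$, then $E\setminus\overline F$ has no bounded component.
\end{lemma}
\begin{proof}
Suppose $D$ is one. Then $\partial E\ne\partial F$, so $\HH^{d-1}(\partial E\cap\partial F)=0$. In a large ball, the perimeters of $E\setminus D$ and $F\cup D$ therefore have the same sum as those of $E$ and $F$. So $F\cup D$ has locally least perimeter. It agrees with $F$ outside a compact set, a contradiction.
\end{proof}

We write points of $\R^{n+1}$ as $(x,t)$. A set $\E\subset\R^{n+1}$ is \textbf{monotone} if $\E+he_{n+1}\subset\E$ for all $h>0$. For a monotone minimizer, $\E-he_{n+1}$ converges as $h\to\pm\infty$ to a cylinder $E_\pm\times\R$, where $E_-\subset E_+$ are minimizers in $\R^n$. The next lemma is standard.

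\begin{lemma}\label{monotone}
Let $\E$ be a monotone minimizer which is not of the form $E\times\R$. Then $\overline{E_-}\subset E_+$, and $\partial\E$ is the graph of a smooth solution $u$ of \eqref{mse} on the domain $E_+\setminus\overline{E_-}$. Moreover $u\to\pm\infty$ at $\partial E_\pm$.
\end{lemma}
\begin{proof}
Since $\E$ is not a cylinder, $E_-\neq E_+$ and $\E+he_{n+1}\ne\E$ for $h>0$. By (F3), $\overline{E_-}\subset E_+$ and $\overline\E+he_{n+1}\subset\E$. So a vertical line meets $\partial\E$ at most once, and it does so exactly when it meets both $\E$ and its exterior. By (F1) these are the lines over $E_+\setminus\overline{E_-}$. The lines over $\overline{E_-}$ lie in $\E$, and those over $\R^n\setminus E_+$ lie in the exterior.

Since $\E$ and its exterior are open, $u$ is continuous and has the stated limits. A continuous local minimizer of the area functional is smooth \cite[Chapter 14]{Giusti}. The domain is connected by (F2).
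\end{proof}

\subsection{Graphs over a cone}\label{graphs}
Let $\C=\partial E_0\subset\R^n$ be a minimal cone with smooth connected link $\Gamma\subset\SSS^{n-1}$ and outward normal $\nu$. In a conical neighborhood of $\C$ we write
\[
x=\rho\,(\omega\cos\theta+\nu(\omega)\sin\theta),\qquad \rho=|x|,\quad\omega\in\Gamma .
\]
The \textbf{graph} of a function $w(\rho,\omega)$ with $|w|/\rho$ small is $\{\theta=w/\rho\}$. A point is \textbf{below} $w$ if $\theta<w/\rho$ and \textbf{above} $w$ if $\theta>w/\rho$. Points outside the conical neighborhood count as below if they lie in $E_0$, and as above otherwise. We use the same terms for functions $w(\rho,\omega,t)$ on $\C\times\R$.

Let $\M(w)$ be the scalar mean curvature of the graph. We choose its sign so that $\M(w)<0$ when the mean curvature vector points into the region below $w$. Put $\langle w\rangle=\rho^{-1}|w|+|\nabla w|+\rho|\nabla^2w|$. Then
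\begin{equation}\label{quad}
\begin{gathered}
\M(w)=(L+\partial_t^2)w+Q(w),\\
|Q(w)-Q(w')|\le C\rho^{-1}(\langle w\rangle+\langle w'\rangle)\langle w-w'\rangle
\end{gathered}
\end{equation}
when $\langle w\rangle$ and $\langle w'\rangle$ are small. Here $Q(0)=0$ and
\[
L=\partial_\rho^2+\frac{n-2}{\rho}\partial_\rho+\frac1{\rho^2}(\Delta_\Gamma+|A_\Gamma|^2).
\]

Let $\mu_1$ be the largest eigenvalue of $\Delta_\Gamma+|A_\Gamma|^2$, with eigenfunction $\phi_1>0$. The cone is \textbf{strictly stable} if $\mu_1<(n-3)^2/4$. In that case we let $\gamma$ be the smaller root of $\gamma(n-3-\gamma)=\mu_1$ and set
\[
J=\rho^{-\gamma}\phi_1,\qquad m=1+\gamma .
\]
Thus $LJ=0$. The cone is \textbf{strictly minimizing} if there is $c>0$ such that, for $0\le\delta<1$, every integral current with boundary $\Gamma$ and support outside $B_\delta$ has mass at least $\HH^{n-1}(\C\cap B_1)+c\delta^{n-1}$.

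\begin{theorem}[{\cite[Theorems 2.1 and 3.2]{HS}}]\label{HS}
Let $\C$ be strictly stable and strictly minimizing. There are minimizers $F^+\supset\overline{E_0}$ and $F^-\supset\R^n\setminus E_0$ with smooth boundaries such that, outside a compact set, $\partial F^\pm$ is the graph of $\pm(1+o(1))J$.
\end{theorem}

\section{An area-minimizing cone generated by a closed curve}\label{cone}
Let $n=N+4$. We write
\[
x=(x',x'',z)\in\R^{N+1}\times\R^2\times\R,\qquad s=|x'|,\quad r=|x''|,\qquad \Pi=\{r=0\}.
\]
\textbf{Invariant} means invariant under $O(N+1)\times O(2)\times O(1)$. In this section all constants are independent of $N$.

\subsection{The generating curve}
An invariant cone is described in $\{s>0\}$ by its section at $s=\sqrt N$, which is a curve $X=(r,z)$ in the half-plane $r>0$. We parametrize the curve by arclength, with tangent $(\cos\vp,\sin\vp)$ and normal $\mathbf n=(-\sin\vp,\cos\vp)$.

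Along the section, the normal of the cone in the coordinates $(s,r,z)$ is parallel to $(-X\cdot\mathbf n/\sqrt N,\mathbf n)$. Apart from the radial one, the principal curvatures are $(1+(X\cdot\mathbf n)^2/N)^{-1/2}$ times
\begin{equation}\label{curv}
-\frac{\vp'}{\lambda},\qquad-\frac{\sin\vp}{r},\qquad-\frac{X\cdot\mathbf n}{N}\ \ (N\text{ times}),\qquad\text{where }\lambda=\frac{N+(X\cdot\mathbf n)^2}{N+|X|^2}.
\end{equation}
So the cone is minimal if and only if
\begin{equation}\label{ode}
\vp'=\lambda\Big(\big(r-\tfrac1r\big)\sin\vp-z\cos\vp\Big).
\end{equation}
Note that $0<\lambda\le1$, and that $\lambda\to1$ on bounded sets as $N\to\infty$. The only vertical line that solves \eqref{ode} is $r=1$.

For a graph $z=g(r)$, put $\psi=(r-\frac1r)g'-g$. Then \eqref{ode} gives
\begin{equation}\label{odeg}
g''=\lambda(1+g'^2)\psi,\qquad \psi'=\big(r-\tfrac1r\big)\lambda(1+g'^2)\psi+\frac{g'}{r^2}.
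\end{equation}
Suppose $g>0$. At a critical point $\psi<0$, so there is at most one critical point, and it is a maximum. At a zero of $\psi$, the derivative $\psi'$ has the sign of $g'$. Hence $\psi$ cannot return to zero on either side of the maximum. We conclude:
\begin{equation}\label{concave}
\text{a positive solution $g$ with a critical point has $g''<0$ everywhere.}
\end{equation}

\begin{definition}
An \textbf{arch} is a solution of \eqref{ode} that leaves a point $(a,0)$ vertically and continues as the graph of a smooth function $g>0$ on $(a,b)$ until it reaches $(b,0)$. A \textbf{profile} is an arch that reaches $(b,0)$ vertically.
\end{definition}

By \eqref{ode} and \eqref{concave}, an arch has $a<1$ and a profile has $b>1$. A profile and its mirror image in $\{z=0\}$ form a smooth closed curve of positive curvature.

\begin{lemma}\label{profile}
There are $a_0,b_0>0$ such that for all large $N$ there is a profile whose value of $b$ is least among all profiles. It lies in $[a_0,b_0]\times[0,3]$.
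\end{lemma}
\begin{proof}
\textit{Step 1. There is $b_0$ such that, for large $N$, no solution leaving $(a,0)$ vertically with $a\le1$ continues as a concave graph with $0<g\le3$ on $(a,b_0)$.}

Otherwise there are such graphs $g_i$ on $(a_i,b_i)$ with $b_i\to\infty$ and $N_i\to\infty$. We pass to subsequences freely.

Suppose first that $g_i(2)\not\to0$. Then $g_i$ converges on $(1,\infty)$ to a bounded positive concave solution $g$ of \eqref{odeg} with $\lambda=1$. It is nondecreasing and $rg'\to0$ at infinity. So $g''\to-g(\infty)<0$, which is impossible.

Suppose next that $g_i(2)\to0$. By concavity $g_i\to0$ uniformly on $(a_i,3]$. The curves start vertically and have locally bounded curvature in $\{r>0\}$, so $a_i\to0$. Now $g_i/g_i(2)$ converges on $(0,\infty)$ to a positive concave solution $U$ of
\[
(re^{-r^2/2}U')'=-re^{-r^2/2}U.
\]
Positivity and concavity give $U'\ge0$, and $rU'\to0$ as $r\to0$. The equation then gives $U'<0$, a contradiction.

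From now on $N$ is also so large that $\lambda\ge\frac12$ on $[0,b_0]\times[0,3]$.

\textit{Step 2. An arch with $b\le b_0$ has $g\le3$.}

Otherwise its two sides are graphs $r=f_-(z)<f_+(z)$ over $[0,3]$, with $f_-'\ge0\ge f_+'$. Both solve
\[
f''=\lambda(1+f'^2)\big(zf'-f+\tfrac1f\big).
\]
Each of the functions $y=1-f_-$ and $y=f_+-1$ is nonincreasing, and satisfies $y''\le-y/2$ while it is positive. By Sturm comparison $y\le0$ at $z=\pi/\sqrt2<3$. Hence $f_+\le1\le f_-$ there, a contradiction.

\textit{Step 3. There is $a_0>0$ such that, for $a\le a_0$, the solution leaving $(a,0)$ vertically is an arch with $b<b_0$ and is not a profile.}

Follow the solution as long as it is a graph with $0<g\le3$ and $r<b_0$. The derivative of $\sin\vp$ with respect to $r$ is the right side of \eqref{ode}. For $r\le\frac12$ this gives $\sin\vp\le(a/r)^{1/4}$. Gronwall's inequality then gives $\sin\vp\le Ca^{1/4}$ for $r\ge\frac12$. Integrating $g'=\tan\vp$, we find $g\le Ca^{1/4}$. A second use of Gronwall's inequality gives $\sin\vp\ge-Ca^{1/4}$. So for small $a$ the curve neither reaches height $3$ nor turns vertical again.

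The graph is concave near $r=a$. While it is concave and increasing we have $g\ge(r-a)g'$, and so $\psi\le(a-\frac1r)g'<0$ provided $a<1/b_0$. Together with \eqref{concave}, this shows that it stays concave. By Step 1 it reaches $z=0$ before $r=b_0$.

\textit{Step 4.} Consider a sequence of arches with $a\ge a_0$ and $b\le b_0$. They are convex arcs in $[a_0,b_0]\times[0,3]$ with bounded length and curvature. So a subsequence converges smoothly to a convex solution arc that starts vertically and ends on $\{z=0\}$. A vertical tangent at an interior point would, by convexity, force a vertical segment. The solution would then be the line $r=1$, which does not return to $\{z=0\}$. So the limit is an arch, and it has $b<b_0$ by Step 1.

Let $a^*\le1$ be the largest number such that every $a<a^*$ gives an arch with $b<b_0$ that is not a profile. By the above, $a^*$ gives an arch with $b<b_0$. It must be a profile, since otherwise all nearby values of $a$ would give arches that are not profiles. The set of profiles with $b\le b_0$ is therefore nonempty. It is compact by Step 3 and the preceding paragraph, so $b$ attains its minimum.
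\end{proof}

We fix the profile given by Lemma~\ref{profile}, with endpoints $(a,0)$ and $(b,0)$. Let $E_0\subset\R^n$ be the open invariant cone with section $\{a<r<b,\ |z|<g(r)\}$, and let $\C=\partial E_0$. Its link $\Gamma$ is diffeomorphic to $\SSS^N\times\SSS^1\times\SSS^1$, and $\overline{E_0}\cap\Pi=\{0\}$.

\subsection{Minimality and the first two Jacobi fields}
Invariant functions on $\Gamma$ are functions on the profile. On them $\Delta_\Gamma+|A_\Gamma|^2$ is a regular Sturm--Liouville operator with Neumann conditions. Let $\mu_1>\mu_2$ be its two largest eigenvalues, with eigenfunctions $\phi_1>0$ and $\phi_2$. The function $\phi_2$ has exactly one zero on the profile, and this zero is simple. We choose the sign so that
\begin{equation}\label{sign}
\phi_2(a,0)>0>\phi_2(b,0).
\end{equation}

\begin{proposition}\label{coneprop}
For large $N$ the cone $\C$ is strictly stable and strictly minimizing. Let $\gamma_2$ be the smaller root of $\gamma_2(n-3-\gamma_2)=\mu_2$. There are absolute constants $c_0,m_0>0$ such that
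\[
1<\gamma_2<\gamma,\qquad 2+c_0\le m\le m_0 .
\]
\end{proposition}
\begin{proof}
The closed generating curves are convex, lie in a fixed compact subset of the half-plane, and solve \eqref{ode}. So they form a smoothly precompact family of embedded curves. On that compact set, the metric of the orbit space of $\SSS^{n-1}$, multiplied by $N$, tends to the Euclidean metric. With \eqref{curv} it follows that
\begin{equation}\label{uniform}
|A_\Gamma|^2\le CN,\qquad\text{and $\Gamma$ has a tubular neighborhood of width }c/\sqrt N.
\end{equation}
The volume of an orbit is proportional to $r(1+|X|^2/N)^{-(N+1)/2}$, which tends to $re^{-|X|^2/2}$. So the Sturm--Liouville operators $N^{-1}(\Delta_\Gamma+|A_\Gamma|^2)$ also form a precompact family of regular problems. Eigenvalues of such problems are simple. Hence $\mu_1\le CN$ and $\mu_1-\mu_2\ge cN$. In particular $\C$ is strictly stable, $\gamma\le C$, and $\gamma-\gamma_2\ge c$.

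Write the $\R^{N+1}$-component of $\nu$ as $f\,x'/s$. The components of $\nu$ lie in the kernel of $\Delta_\Gamma+|A_\Gamma|^2$, so
\[
(\Delta_\Gamma+|A_\Gamma|^2)f=Ns^{-2}f .
\]
The function $f$ is invariant and has the sign of $-X\cdot\mathbf n$, which is positive at $(a,0)$ and negative at $(b,0)$. Also $s<1$ on $\Gamma$. Testing with the positive and negative parts of $f$ gives $\mu_2>N$. Since $n-3=N+1$, this means $\gamma_2>1$. The bounds on $m$ follow.

It remains to prove strict minimality. Put $k=n-1$ and $y=k\theta$. By \eqref{uniform} the coordinates $(\rho,\omega,\theta)$ are valid for $|y|\le3$. Let $\varpi$ be the pullback of the volume form of $\Gamma$ under $x\mapsto\omega$. It is closed. If $\kappa_i$ are the principal curvatures of $\Gamma$, then $\sum\kappa_i=0$ and \eqref{uniform} give
\[
|\varpi|^{-2}=\rho^{2k-2}\prod_i(\cos\theta+\kappa_i\sin\theta)^2\ge\rho^{2k-2}\Big(1-\frac{Cy^2}{N}\Big).
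\]
For $\Phi=\rho^k(1-y^2/8)$ and $|y|\le3$ we have
\[
k^{-2}|d\Phi|^2=\rho^{2k-2}\Big(1-\frac{3y^2}{16}+\frac{y^4}{64}\Big)\le\rho^{2k-2}\Big(1-\frac{3y^2}{64}\Big).
\]
So $k^{-1}d\Phi\wedge\varpi$ has norm at most $1$ when $N$ is large.

Let $0\le\delta<1$. On $\{\rho\ge\delta\}$ the form $k^{-1}(\Phi+\delta^k/8)_+\,\varpi$ vanishes where $|y|=3$. Extended by zero, it is a locally Lipschitz form whose differential has norm at most $1$. By mollification and Stokes' theorem, a current with boundary $\Gamma$ and support outside $B_\delta$ has mass at least
\[
k^{-1}(1+\delta^k/8)\,\HH^{k-1}(\Gamma)=(1+\delta^k/8)\,\HH^k(\C\cap B_1).\qedhere
\]
\end{proof}

\section{Minimizers asymptotic to the second Jacobi field}\label{touch}
From now on $N$ is large and fixed. Constants may depend on $N$ unless we call them absolute. We first perturb the end of $\C$ by the usual method (cf. \cite{CHS,Chan}).

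\begin{lemma}\label{exterior}
There are $R_0>0$, $\alpha>\gamma_2$ and a smooth invariant function $w_0$ on $\C\setminus B_{R_0}$ such that $\M(w_0)=0$ and $\langle w_0-\rho^{-\gamma_2}\phi_2\rangle\le C\rho^{-\alpha-1}$.
\end{lemma}
\begin{proof}
Choose $\alpha\in(\gamma_2,\gamma_2+1)$ so that $L$ has no homogeneous solution of degree $-\alpha$. On $\C\setminus B_{R_0}$ the operator $L$ has a right inverse from the weighted $C^{0,1/2}$ space of invariant functions of order $\rho^{-\alpha-2}$ to the weighted $C^{2,1/2}$ space of order $\rho^{-\alpha}$. By scaling, its norm is independent of $R_0$.

We must solve $Lv=-Q(\rho^{-\gamma_2}\phi_2+v)$. For $v$ in the unit ball, the right side is of order $\rho^{-2\gamma_2-3}$. Its Lipschitz constant in $v$ is $O(R_0^{-1-\gamma_2})$, by the H\"older version of \eqref{quad}. The contraction principle applies for large $R_0$.
\end{proof}

We say that a minimizer $E\subset\R^n$ is \textbf{asymptotic to} $w_0$ if there is $C$ such that, outside some ball, $E$ contains all points below $w_0-CJ$ and no point above $w_0+CJ$.

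The blow-downs of such a set converge to $E_0$. By (F1), outside a larger ball $\partial E$ is the graph of a function $w$ with $\langle w\rangle\to0$. The difference $w-w_0$ solves a linear elliptic equation, and Schauder estimates give $\langle w-w_0\rangle\le C\rho^{-\gamma-1}$. Since $\gamma>\gamma_2$,
\begin{equation}\label{asymp}
\langle w-\rho^{-\gamma_2}\phi_2\rangle=o(\rho^{-\gamma_2-1}).
\end{equation}

The next proposition says that such a minimizer cannot touch $\Pi$ without crossing it. Step 2 of the proof is a nodal domain argument in the spirit of Rad\'o.

\begin{proposition}\label{notouch}
Let $E$ be an invariant minimizer asymptotic to $w_0$. If $E\cap\Pi=\emptyset$, then $\partial E\cap\Pi=\emptyset$.
\end{proposition}
\begin{proof}
We begin with an observation about any minimizer $F$ in $\R^n$ that is invariant under $O(N+1)\times O(2)$:
\begin{equation}\label{obs}
\begin{gathered}
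\text{$\partial F$ is smooth in $\{s>0\}$;}\\
\text{if $F\cap\Pi=\emptyset$, then $\partial F\cap\Pi\cap\{s>0\}=\emptyset$.}
\end{gathered}
\end{equation}
Indeed, an orbit with $s>0$ has dimension at least $N>n-8$, so it cannot be singular. At a regular point of $\partial F$ on $\Pi$ the normal is fixed by $O(2)$. It is therefore tangent to $\Pi$, and $\Pi$ enters $F$.

Suppose now that $E\cap\Pi=\emptyset$ and $\partial E\cap\Pi\ne\emptyset$.

\textit{Step 1. The set $E$ is Steiner symmetric in $z$, and $0\in\partial E$.}

For every $s_1$ the set $E\cap\{s<s_1\}$ is bounded. For large $s$, the section of $E$ in the $(r,z)$ half-plane is, after scaling, bounded by a $C^2$-small perturbation of the generating curve. That curve has positive curvature, so the section is convex. It is also symmetric in $z$.

Hence Steiner symmetrization in $z$ changes $E$ only in a bounded set. It does not increase the perimeter of $E\cap\{s<s_1\}$ \cite[Theorem 14.4]{Maggi}. So the symmetrized set is a minimizer, and it equals $E$. Thus
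\begin{equation}\label{steiner}
(x',x'',z)\in E\ \text{ and }\ |\tilde z|\le|z|\quad\Longrightarrow\quad(x',x'',\tilde z)\in E .
\end{equation}
By \eqref{obs}, a point of $\partial E\cap\Pi$ lies on the $z$-axis. By \eqref{steiner}, $0\in\overline E$, and so $0\in\partial E$.

\textit{Step 2. We have $E\subset\{\sqrt N r\le bs\}$.}

Let $O=E\setminus\overline{E_0}$ and $I=E_0\setminus\overline E$. Outside a large ball these are the sets $\{0<\theta<w/\rho\}$ and $\{w/\rho<\theta<0\}$. By \eqref{sign} and \eqref{asymp}, for each large $\rho$ the function $w$ has a single zero on the profile, and it is positive on the side of $(a,0)$. So outside a large ball each of $O$ and $I$ is nonempty and connected. By Lemma~\ref{unbounded}, $O$ and $I$ are connected.

Let $\pi(x)=(s,r)$. Both $E$ and $E_0$ satisfy \eqref{steiner}, so $\pi(O)\cap\pi(I)=\emptyset$. The set $\pi(I)$ is connected, unbounded, and contained in the sector
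\[
Z=\pi(E_0)=\{as<\sqrt Nr<bs\}.
\]
By \eqref{sign}, $O$ contains points with $\sqrt Nr<as$.

Suppose that $E$ contains a point with $\sqrt Nr>bs$. This point lies in $O$. Then $\pi(O)$ contains a path that crosses $Z$ from one side to the other. The path avoids the vertex because $0\notin E$. It therefore separates the points of $Z$ near the vertex from those far away. Hence $I$ misses a neighborhood of $0$, that is, $E_0\subset E$ near $0$. By (F3) we get $E=E_0$, contrary to \eqref{asymp}.

\textit{Step 3. Every tangent cone $E'$ of $E$ at $0$ equals $E_0$.}

By (F1) and the previous steps, $E'$ is a nonempty invariant minimizing cone which satisfies \eqref{steiner} and
\begin{equation}\label{confined}
E'\subset\{0<\sqrt Nr\le bs\}.
\end{equation}

We claim that $\overline{E'}$ contains no point of the $z$-axis other than $0$. A tangent cone at such a point would be a nonempty minimizer that is independent of $z$ and satisfies \eqref{confined}. It would be given by a nonempty open set of ratios $\sqrt Nr/s$ in $(0,b]$. Such a set has at least two boundary points in $[0,b]$. But $0$ is excluded by \eqref{obs}, and the only positive ratio that gives a minimal cone is $1$. This proves the claim.

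By the claim, \eqref{confined} and \eqref{obs}, the section of $E'$ at $s=\sqrt N$ is a smooth region with compact closure in $\{r>0\}$. By \eqref{steiner}, each of its components is bounded by a closed solution of \eqref{ode} that is symmetric in $z$ and has $\cos\vp\ge0$ on its upper half.

If $\cos\vp=0$ at a point with $z>0$, then $\vp'=0$ there. By \eqref{ode} we would have $r=1$ at that point, and the curve would be the line $r=1$. So the upper half is a profile. By \eqref{confined} its right endpoint is at most $b$. Since $b$ is least among all profiles, the endpoint is $(b,0)$. By uniqueness for \eqref{ode}, the curve is the generating curve of $\C$. Hence $E'=E_0$.

So $\partial E$ has the same density at $0$ as at infinity. By the monotonicity formula $E$ is a cone, and $E=E_0$. This again contradicts \eqref{asymp}.
\end{proof}

\section{Entire minimal graphs with prescribed asymptotics}\label{entire}
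For $0<\ep\le1$ we construct an entire solution whose level set at height $t$ is asymptotic to the graph of $w_0+\ep tJ$. All estimates will be uniform in $\ep$.

\subsection{Barriers}
For parameters $A,T\ge1$ put
\[
\sigma=(T^2+\ep^2t^2+\ep^2\rho^2)^{1/2},\qquad \ell(t)=A^{\frac1{m+2}}(T^2+\ep^2t^2)^{\frac1{2m}},
\]
and define
\begin{equation}\label{wpm}
w^\pm=w_0+J(\ep t\pm A\Psi),\qquad\Psi=\sigma^{1+2/m}\rho^{-2}.
\end{equation}
It is convenient to set $q=\sigma\rho^{-m}$ and $\eta=Aq^{1+2/m}$, so that $AJ\Psi=\rho\,\eta\,\phi_1$. Both $q$ and $\eta$ decrease in $\rho$. If $K$ and $A$ are fixed and $T\to\infty$, then
\begin{equation}\label{eta}
\eta=(1+o(1))(\ell/\rho)^{m+2}\quad\text{for }\rho\le5K\ell,\qquad |\ell'|+\ell\,|\ell''|=o(1),
\end{equation}
uniformly in $t$ and $\ep$.

\begin{lemma}\label{outer}
If $K$ and $A$ are sufficiently large and $T\ge T(K,A)$, then $\M(w^+)<0<\M(w^-)$ on $\{\rho\ge K\ell(t)\}$.
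\end{lemma}
\begin{proof}
Since $LJ=0$,
\[
(L+\partial_t^2)(J\Psi)=J\Big(\Psi_{\rho\rho}+\Psi_{tt}+\frac{n-2-2\gamma}{\rho}\Psi_\rho\Big).
\]
Because $\ep\le\sigma/\rho$, we have $|\Psi_{\rho\rho}|+|\Psi_{tt}|\le C\rho^{-2}\Psi$ with $C$ absolute. Also $\rho\Psi_\rho\le-(1-\frac2m)\Psi$. By Proposition~\ref{coneprop}, $1-\frac2m$ is bounded below and $\gamma$ is bounded above by positive absolute constants. Since $N$ is large,
\[
(L+\partial_t^2)(AJ\Psi)\le-\rho^{-2}AJ\Psi=-\rho^{-1}\eta\,\phi_1 .
\]

In the region considered, \eqref{eta} gives $\eta\le2K^{-m-2}\le1$. Hence $q\le q^{2/m}\le A^{-2/(m+2)}$. Since $\gamma_2>1$,
\[
\langle w_0\rangle\le C\rho^{-2}\le Cq^{2/m},\qquad\langle w^\pm-w_0\rangle\le C(q+\eta).
\]
By \eqref{quad},
\[
\begin{aligned}
|Q(w^\pm)-Q(w_0)|&\le C\rho^{-1}(q^{2/m}+\eta)(q+\eta)\\
&\le C\rho^{-1}\eta\,\big(A^{-1}+A^{-\frac2{m+2}}+K^{-m-2}\big),
\end{aligned}
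\]
where $C$ does not depend on $K$, $A$, $T$ or $\ep$. The lemma follows, because $\M(w_0)=0$ and $(L+\partial_t^2)(tJ)=0$.
\end{proof}

Near the axis $\{x=0\}$ we close these barriers with pieces of the sets $F^\pm$ from Theorem~\ref{HS}. We choose the constants in the following order.

\smallskip
(1) Fix $K$ large. On $K\le\rho\le5K$ the boundary of $(2K)^{-2/m}F^\pm$ is the graph of a function whose ratio to $\pm\rho^{-m-1}\phi_1$ is close to $(\rho/2K)^2$. In particular the ratio is less than $\frac12$ at $\rho=K$ and greater than $2$ at $\rho=4K$.

(2) Compact pieces of $\partial F^\pm$ are strictly stable. On such a piece we solve the Jacobi equation with right side $-1$ and move the boundary by a small multiple of the solution. This deforms $(2K)^{-2/m}F^\pm$ into an open set $D^\pm$ whose boundary in $\overline{B_{5K}}$ has mean curvature vector pointing strictly into $D^\pm$. We keep the inequalities in (1). We also keep the inclusions $D^+\supset\overline{E_0}$ and $D^-\supset\R^n\setminus E_0$.

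(3) Fix a small $\delta\in(0,1)$ such that $D^+\cap D^-$ contains $\overline{B_\delta}$ and $\{|\theta|\le2\delta\phi_1\}\cap\overline{B_{5K}}$.

(4) On $K\ell\le\rho\le5K\ell$ we have $|\ep t|\le25K^2A^{-m/(m+2)}A\Psi$. Fix $A$ so large that the factor $25K^2A^{-m/(m+2)}$ is less than $\frac1{10}$, that Lemma~\ref{outer} applies, and that $A^{1/(m+2)}\delta^{1+1/m}\ge1$.

(5) Fix $T_0$ so large that Lemma~\ref{outer} and the following two statements hold for all $T\ge T_0$. First, the hypersurface $\{x\in\ell(t)\partial D^\pm,\ |x|\le5K\ell(t)\}$ has mean curvature vector pointing strictly into $\{x\in\ell(t)D^\pm\}$. Second, on $K\ell\le\rho\le5K\ell$ the ratio of $w^\pm$ to $\pm\rho(\ell/\rho)^{m+2}\phi_1$ lies in $[\frac34,\frac54]$. Both are possible by \eqref{eta}, (4) and $w_0=o(\rho)$.

\smallskip
For $T\ge T_0$, let $\U_T^+$ be the set of points $(x,t)$ that satisfy both of the following conditions:
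\begin{enumerate}
\item[(a)] if $|x|\le4K\ell(t)$, then $x\in\ell(t)D^+$;
\item[(b)] if $|x|\ge K\ell(t)$, then $(x,t)$ is below $w^+$.
\end{enumerate}
Define $\U_T^-$ in the same way, using $D^-$ and ``above $w^-$''. These conditions are open in $(x,t,T)$. By (1) and (5), the two pieces of each barrier cross:
\begin{equation}\label{cross}
\begin{gathered}
\text{on $|x|=K\ell$, the non-strict form of (a) implies (b);}\\
\text{on $|x|=4K\ell$, the non-strict form of (b) implies (a).}
\end{gathered}
\end{equation}

\subsection{Existence and uniform growth bounds}
In the statement below, $w^\pm$ and $\ell$ are taken with $T=T_0$.

\begin{proposition}\label{existence}
For every $\ep\in(0,1]$ there is an invariant entire solution $u_\ep$ of \eqref{mse} with the following properties. The constant $C$ is independent of $\ep$.
\begin{enumerate}
\item[(i)] In $\{|x|>K\ell(t)\}$, the set $\E_\ep=\{t>u_\ep(x)\}$ contains all points below $w^-$ and no point above $w^+$.
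\item[(ii)] $|\ep u_\ep(x)|\le C(1+|x|)^m$ for all $x\in\R^n$.
\item[(iii)] $\ep u_\ep(x)\ge C^{-1}|x|^m$ for $x\in\Pi$ with $|x|\ge C$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1. Dirichlet problems.} Let $R$ be large. Define a continuous invariant function $f$ on $\partial B_R$ as follows. Between the graphs of $w_0-\delta R^mJ$ and $w_0+\delta R^mJ$, put $\ep f=(R\theta-w_0)/J$. Above them put $\ep f=\delta R^m$, and below them put $\ep f=-\delta R^m$.

Let $v$ solve \eqref{mse} in $B_R$ with boundary values $f$ \cite[Chapter 13]{Giusti}. By uniqueness $v$ is invariant. We claim that
\begin{equation}\label{trap}
S=\{(x,t):|x|\le R,\ t\ge v(x)\}\subset\U_T^+\qquad\text{for all }T\ge T_0.
\end{equation}

If $|\ep t|\ge\delta R^m$, then $\delta\ell(t)\ge R$ by (4). So $\overline{B_R}\times\{t\}\subset\U_T^+$ by (3). Suppose next that $|\ep t|<\delta R^m$, $|x|=R$ and $t\ge f(x)$. Then $x$ lies on or below the graph of $w_0+\ep tJ$. This gives (b). It also gives (a) by (3), since $|w_0+\ep tJ|\le2\delta R\phi_1$ for large $R$. So only points of $S$ with $|x|<R$ and $|\ep t|<\delta R^m$ can violate \eqref{trap}.

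It follows that the set of $T\ge T_0$ for which $S\subset\U_T^+$ is open. It contains all large $T$, because then $\delta\ell\ge R$ for every $t$.

To see that it is closed, let $T$ be a limit of such values. Then $S$ satisfies the non-strict form of (a) where $|x|<4K\ell$, and the non-strict form of (b) where $|x|>K\ell$. Suppose some point of $S$ is not in $\U_T^+$. By \eqref{cross}, either it lies on $\{x\in\ell\,\partial D^+\}$ and has $|x|<4K\ell$, or it lies on the graph of $w^+$ and has $|x|>K\ell$. In both cases the graph of $v$ touches, at an interior point, a hypersurface whose mean curvature vector points strictly to the side containing the graph. This contradicts the maximum principle, and \eqref{trap} follows.

In the same way, the subgraph of $v$ lies in $\U_T^-$. Now take $T=T_0$ and let $R\to\infty$. Along a subsequence, the sets $\{t>v\}$ converge to an invariant monotone minimizer $\E_\ep\subset\R^{n+1}$ with property (i).

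\textit{Step 2. The limit is an entire graph.} Let $\ep_j\in(0,1]$ be arbitrary and let $\tau_j\to+\infty$. After passing to a subsequence, the sets
\[
\E^j=\tau_j^{-1/m}\big(\E_{\ep_j}-\ep_j^{-1}\tau_je_{n+1}\big)
\]
converge to a monotone minimizer $\E^\infty$. Under this change of variables, $K\ell$ converges to the constant $KA^{1/(m+2)}$ and $w^-$ converges to $(1-A\rho^{-2})J$, locally uniformly in $(x,t)$. So there is $\rho_1$ such that $\E^\infty$ contains every point $(x,t)$ with $|x|>\rho_1$ that is below $J/2$.

Let $F\times\R\subset\E^\infty$ be the limit of $\E^\infty+he_{n+1}$ as $h\to+\infty$. Then $F$ is a minimizer, and it too contains the points below $J/2$ with $|x|>\rho_1$. The boundary of $\frac12F^+$ is asymptotic to the graph of $2^{-m}J$. Hence $\frac12F^+\setminus\overline F$ is bounded, and it is empty by Lemma~\ref{unbounded}. In particular $0\in F$. By (F1), a fixed ball about the origin lies in $\E^j$ for large $j$.

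The sequences were arbitrary. So there is $C$, independent of $\ep$, such that
\[
(x,\tau/\ep)\in\E_\ep\qquad\text{whenever }\tau\ge C\text{ and }|x|\le\tau^{1/m}/C .
\]
The same argument with $w^+$ and $F^-$ shows that $(x,-\tau/\ep)$ then lies in the exterior of $\E_\ep$. By Lemma~\ref{monotone}, $\partial\E_\ep$ is the graph of an entire solution $u_\ep$, and (ii) holds.

Finally, let $x\in\Pi$ and $|x|>K\ell(t)$. Then $(x,t)$ is above $w^+$, so $u_\ep(x)\ge t$ by (i). By the definition of $\ell$ this gives (iii).
\end{proof}

\section{The limit graph}\label{limit}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{existence}(ii) and (iii), the restriction of $u_\ep$ to $\Pi$ attains its minimum at some point $p_\ep$. Both $p_\ep$ and $\ep u_\ep(p_\ep)$ are bounded independently of $\ep$. Choose $\ep_j\to0$ so that $p_{\ep_j}\to p\in\Pi$ and $\ep_ju_{\ep_j}(p_{\ep_j})\to\tau_*$. Put
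\[
u_j=u_{\ep_j}-u_{\ep_j}(p_{\ep_j}).
\]
Along a further subsequence, the sets $\{t>u_j(x)\}$ converge to an invariant monotone minimizer $\E$ with $(p,0)\in\partial\E$.

We pass to the limit in Proposition~\ref{existence}(i). There are constants $R_*$ and $C_*$ such that, in $\{|x|>R_*\}$ and at every height $t$,
\begin{equation}\label{limittrap}
\begin{gathered}
\E\text{ contains all points below }w_0+(\tau_*-C_*\rho^{-2})J,\\
\text{and no point above }w_0+(\tau_*+C_*\rho^{-2})J.
\end{gathered}
\end{equation}

Suppose that $\E=E\times\R$. Then $E$ is an invariant minimizer asymptotic to $w_0$, and $p\in\partial E\cap\Pi$. If $x\in E\cap\Pi$, then $(x,-1)\in\E$, so $u_j(x)<-1$ for large $j$ by (F1). This is impossible, because $u_j\ge0$ on $\Pi$. Hence $E\cap\Pi=\emptyset$, contrary to Proposition~\ref{notouch}.

So $\E$ is not a cylinder. By Lemma~\ref{monotone}, $\partial\E$ is the graph of a solution $u$ over $\Omega=E_+\setminus\overline{E_-}$, with $u\to\pm\infty$ at $\partial E_\pm$. The bounds \eqref{limittrap} do not depend on $t$, so they also hold for $E_\pm$. In particular $\partial E_\pm\neq\emptyset$ and $\Omega\ne\R^n$. This proves (i).

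By (F1), $u_j\to u$ locally uniformly in $\Omega$. The convergence is smooth by the interior gradient estimate \cite{BDM}. The vertical lines over $\overline{E_-}$ lie in $\E$, and those over $\R^n\setminus E_+$ lie in its exterior. So $u_j\to-\infty$ on the first set and $u_j\to+\infty$ on the second. This proves (ii).

For fixed $\ep$ we have $\ell(t)=o(|t|)$, and $w^\pm=o(\rho)$ on each set $\{\rho\ge c|t|\}$. So by Proposition~\ref{existence}(i), the graph of $u_j$ has tangent cone $\C\times\R$ at infinity. The same holds for $u$ by \eqref{limittrap}. The rest of (iii) follows from Proposition~\ref{coneprop} and Proposition~\ref{existence}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nobound}]
Take $x_0\in\Omega$ and let $d$ be its distance from $\partial\Omega$. Choose $\beta\in(d/R,d)$ and put
\[
v_j(x)=\beta^{-1}\big(u_j(x_0+\beta x)-u_j(x_0)\big).
\]
The ball $\overline{B_\beta(x_0)}$ lies in $\Omega$, while $B_{\beta R}(x_0)$ does not. The first assertion now follows from Theorem~\ref{main}(ii).

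Suppose all $v_j$ satisfied \eqref{BGest} with one constant $C$. Then $M_j(\rho)=\sup_{B_\rho}|v_j|$ would satisfy $M_j'\le C(1+M_j/\rho)$ almost everywhere. Since $M_j(1)$ is bounded, so would be $M_j(R)$, a contradiction.
\end{proof}

\subsection{The width of the domain and the gradient exponent}
Outside a large ball, $\partial E_\pm$ is the graph of a function $w_\pm$ with $\langle w_\pm\rangle\to0$. There $\Omega$ is the region between these two graphs. It is very thin.

\begin{lemma}\label{thin}
For every $\alpha<n-3-\gamma$ we have $0<w_+-w_-\le C(\alpha)\rho^{-\alpha}$ for large $\rho$.
\end{lemma}
\begin{proof}
Let $h=w_+-w_-$. It is positive because $\overline{E_-}\subset E_+$, and $h\le C\rho^{-\gamma-2}$ by \eqref{limittrap}. It solves a linear equation $\tilde Lh=0$, where $|(\tilde L-L)f|\le o(1)\rho^{-1}\langle f\rangle$ as $\rho\to\infty$.

We may assume $\alpha>\gamma$. Then
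\[
L(\rho^{-\alpha}\phi_1)=(\alpha-\gamma)(\alpha+\gamma-n+3)\rho^{-\alpha-2}\phi_1<0 ,
\]
and the same holds with $\gamma+1$ in place of $\alpha$. So for large $\rho_1$, and all $B,\delta>0$, the function $H=(B\rho^{-\alpha}+\delta\rho^{-\gamma-1})\phi_1$ satisfies $\tilde LH<0$ on $\{\rho\ge\rho_1\}$.

Choose $B$ so that $h\le B\rho^{-\alpha}\phi_1$ at $\rho=\rho_1$. The quotient $h/H$ tends to $0$ at infinity and has no positive interior maximum. Hence $h\le H$. Now let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exponent}]
Fix $\alpha<n-3-\gamma$, a point $\omega\in\Gamma$ and a large $\rho$. The arc $\{w_-<\rho\theta<w_+\}$ over $(\rho,\omega)$ lies in $\Omega$ and has length at most $C\rho^{-\alpha}$. Along it $u$ runs from $-\infty$ to $+\infty$. So it contains a point $x$ with
\[
|x|=\rho,\qquad|u(x)|\le\rho,\qquad|\nabla u(x)|\ge c\rho^{\alpha+1}.
\]

Fix $x_0\in\Omega$ and apply \eqref{green} to the graph of $u_j$, translated so that $(x_0,u_j(x_0))$ is the origin. By (F1) these graphs converge smoothly on compact subsets of $\R^{n+1}$ to the translated graph of $u$. So the supremum on the right side of \eqref{green} stays bounded. Letting $j\to\infty$, we obtain $c\rho^{\alpha+1}\le C\rho^\kappa$ for all large $\rho$. Hence $\kappa\ge n-2-\gamma=n-1-m\ge n-1-m_0$.
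\end{proof}

\end{document}
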